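# A uniform spectral gap for Teichmüller curves in $\mathcal H(2)$ and McMullen's expander conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the first eigenvalue of the Laplacian is bounded below uniformly over all Teichmüller curves in the stratum $\mathcal H(2)$. This proves McMullen's conjecture that the $\mathrm{SL}_2(\mathbb Z)$-orbit graphs of primitive square-tiled surfaces in $\mathcal H(2)$ are expanders. It also shows that the Teichmüller flow mixes at a common exponential rate for all ergodic $\mathrm{SL}_2(\mathbb R)$-invariant probability measures on this stratum. The main new ingredient is an ergodicity theorem for the infinite measure space of pairs of distinct surfaces with the same periods.

## 1. Introduction

The Teichmüller flow is exponentially mixing for every ergodic $\mathrm{SL}_2(\mathbb R)$-invariant probability measure on a stratum of abelian differentials. This is due to Avila, Gouëzel and Yoccoz [AGY] for Masur–Veech measures and to Avila and Gouëzel [AG] in general. Hamenstädt [Ha] recently gave a proof by symbolic coding.

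In these theorems the rate depends on the measure, and one would like a uniform statement analogous to Selberg's $3/16$ theorem. Magee [Ma] proved one for congruence covers of a fixed stratum component. When the genus may grow, there are Teichmüller curves with arbitrarily small gap [MW]. This paper concerns varying invariant measures in a fixed stratum.

The basic case is the stratum $\mathcal H(2)$ of genus two forms with a double zero. It contains infinitely many closed $\mathrm{SL}_2(\mathbb R)$-orbits $O$. The associated Teichmüller curves $W=\mathrm{SO}(2)\backslash O$ are hyperbolic orbifolds of finite area. They are the components of the Weierstrass curves $W_D$ [Mc1, Mc2].

When $D$ is a square, these curves come from square-tiled surfaces that are *primitive*, meaning that their periods generate $\mathbb Z^2$. McMullen conjectured that the Schreier graphs of the $\mathrm{SL}_2(\mathbb Z)$-orbits of these surfaces form an expander family; see [JM3, Conjecture 1.1]. The best previous results I know are those of Jeffreys and Matheus. The graphs are eventually non-planar [JM1], their genus tends to infinity [JM3], and a graph with $v$ vertices has diameter $O(v^{2/3}\log v)$ [JM2].

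Let $\lambda_1(W)$ denote the bottom of the spectrum of the Laplacian on functions of mean zero.

**Theorem A.** *There is $\varepsilon>0$ such that $\lambda_1(W)\ge\varepsilon$ for every Teichmüller curve $W$ generated by a form in $\mathcal H(2)$.*

The theorem covers both square and non-square discriminants. Put $a_t=\mathrm{diag}(e^{t/2},e^{-t/2})$.

**Corollary B.**

1. *McMullen's conjecture holds. For any fixed finite generating set of $\mathrm{SL}_2(\mathbb Z)$, the orbit graphs of primitive square-tiled surfaces in $\mathcal H(2)$ form an expander family. In particular their diameters are $O(\log v)$.*
2. *There are $C,\delta>0$ such that, for every ergodic $\mathrm{SL}_2(\mathbb R)$-invariant probability measure on the area one locus of $\mathcal H(2)$, all $f,f'$ of mean zero and all $t\geq 0$,*
$$|\langle a_tf,f'\rangle|\le Ce^{-\delta t}\,(\|f\|_2+\|\partial_\theta f\|_2)(\|f'\|_2+\|\partial_\theta f'\|_2).$$
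*Here $\partial_\theta$ is the derivative along $\mathrm{SO}(2)$.*
3. *The gonality of $W$ is at least $\varepsilon\,\mathrm{area}(W)/8\pi$.*

The proof uses compactness and gives no numerical value for $\varepsilon$.

**Outline.** Each Teichmüller curve lies on a Hilbert modular surface, and these surfaces have a uniform spectral gap. We push an almost invariant function forward from the curve to the surface. Because the second Lyapunov exponent $1/3$ is less than $1/2$, the contribution of a single sheet of the curve decays too slowly to be compatible with that gap. This comparison of exponents is in the spirit of Gamburd's work on thin groups [Ga].

The difficulty is that different sheets might cancel. In the limit, their correlation is an invariant function on the space of pairs of surfaces with the same periods. We prove that this space is ergodic (Theorem C). The correlation is therefore a constant, which must be nonnegative, so there is no cancellation.

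The proof of Theorem C is a version of Hopf's argument. In place of recurrence it uses the leading asymptotics of complementary series, in the manner of Harish-Chandra and Jacquet.

## 2. Setting and quoted results

### 2.1. The period map

Let $M$ be the area one locus of $\mathcal H(2)$, with its Masur–Veech probability measure $\mu$. It is a manifold, since its surfaces have no nontrivial translation automorphisms.

Each $(C,\omega)\in M$ carries a spin form $q:H_1(C,\mathbb Z/2)\to\mathbb Z/2$, satisfying $q(x+y)=q(x)+q(y)+x\cdot y$. On a smooth simple loop avoiding the zero, $q$ is the turning number plus one. This form is odd [KZ], so it equals $1$ on ten of the fifteen nonzero classes.

Give $\mathbb R^4=\mathbb R^2\oplus\mathbb R^2$ the sum of the two area forms, and put
$$G=\mathrm{Sp}(\mathbb R^4),\qquad H=G_1\times G_2=\mathrm{SL}_2(\mathbb R)\times \mathrm{SL}_2(\mathbb R)\subset G .$$
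We regard $a_t$, the group $K=\mathrm{SO}(2)$ and the upper triangular group $B$ as lying in $G_1$.

Let $X$ be the space of pairs $(\Lambda,q)$, where $\Lambda\subset\mathbb R^4$ is a self-dual symplectic lattice and $q$ is an odd quadratic form on $\Lambda/2\Lambda$. This is the quotient of $G$ by a level two congruence subgroup of $\mathrm{Sp}_4(\mathbb Z)$. Let $m$ be its invariant probability measure.

We also write $\omega$ for the period map $H_1(C,\mathbb R)\to\mathbb C=\mathbb R^2$. Let $N$ be the space of triples $(C,\omega,\eta)$ such that $(C,\omega)\in M$ and
$$(\omega,\eta):H_1(C,\mathbb R)\to\mathbb R^2\oplus\mathbb R^2$$
is a symplectic isomorphism. Then $N\to M$ is a principal $G_2$-bundle. The group $G_1$ acts on $(C,\omega)$ as usual and transports $\eta$ by the flat connection. Thus $H$ acts on $N$. The map
$$\pi:N\to X,\qquad (C,\omega,\eta)\mapsto\big((\omega,\eta)H_1(C,\mathbb Z),\,q\big)$$
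is $H$-equivariant. It is a local diffeomorphism, because periods are local coordinates on $\mathcal H(2)$.

The lift $\nu$ of $m$ to $N$ is the product of $\mu$ with a Haar measure on the fibres. Indeed, in period coordinates both measures are invariant under $\mathrm{Sp}(H_1(C,\mathbb R))$. In particular $\nu(N)=\infty$.

Define
$$Z=\{(p,p')\in N\times N:\ \pi(p)=\pi(p'),\ p\ne p'\}.$$
The diagonal is open and closed in the fibre product $N\times_XN$, and $Z$ is its complement. The fibre product maps to $X$ by an $H$-equivariant local diffeomorphism. Let $\rho$ be the lift of $m$ to it.

**Theorem C.** *The action of $H$ on $(Z,\rho)$ is ergodic.*

Groups act on functions by $(gf)(z)=f(g^{-1}z)$. We use the self-adjoint averaging operators
$$A_t=\int_K\int_K k\,a_t\,k'\,dk\,dk',$$
and write $A_t'$ for the corresponding operators of $G_2$.

### 2.2. Quoted results

**(F1) Invariant measures** [Mc3]. The ergodic $\mathrm{SL}_2(\mathbb R)$-invariant probability measures on $M$ are $\mu$ and the measures on the countably many closed orbits.

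**(F2) Isolation** [EMM, Proposition 2.13]. For each closed orbit $O$ there is a $K$-invariant function $\alpha:M\to[1,\infty]$, infinite exactly on $O$, with the following properties.

- Its sublevel sets are relatively compact in $M\setminus O$.
- There is $b>0$ such that for each $c\in(0,1)$ we have $A_t\alpha\le c\alpha+b$ for all large $t$.
- The ratio $\alpha(gx)/\alpha(x)$ is bounded above and below, uniformly for $x\notin O$ and $g$ in a compact set.

**(F3) Lyapunov exponents** [Ba, EKZ]. The normalized Kontsevich–Zorich exponents of $\mu$ are $\pm1,\pm\frac13$.

**(F4) The automorphic gap** ([Se, GJ]; see [BB] for a stronger bound). Let $F$ be $\mathbb Q\times\mathbb Q$ or a real quadratic field. Let $Y$ be the quotient of $H=\mathrm{SL}_2(F\otimes\mathbb R)$ by a congruence lattice. The Laplacian of each factor has spectrum in $\{0\}\cup[3/16,\infty)$. Hence, on $L^2(Y)$,
$$\|A_t-P_1\|\le C_0e^{-t/4},\qquad \|A_t'-P_2\|\le C_0e^{-t/4},$$
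where $P_i$ is the projection onto the $G_i$-invariant functions and $C_0$ is an absolute constant.

**(F5) One-cylinder surfaces.** Fix a small open box in period coordinates of $\mathcal H(2)$. Among its points with periods in $L^{-1}\mathbb Z^2$, the proportion consisting of a single horizontal cylinder tends to $4/9$ as $L\to\infty$.

Independence of the box is the equidistribution theorem of [DGZZ, §1]. The value comes from the count in [Zo]: the numbers of one-cylinder and two-cylinder surfaces with at most $n$ squares are asymptotic to $\zeta(4)n^4/24$ and $\frac54\zeta(4)n^4/24$.

We recall why (F4) applies to closed orbits [Mc1]. The preimage $N_O\subset N$ of a closed orbit $O$ is a single $H$-orbit. Let $\phi$ be an affine pseudo-Anosov map of a surface in $O$. The integral self-adjoint endomorphism $\phi_*+\phi_*^{-1}$ acts by distinct scalars on $\ker\omega$ and on its symplectic complement. It generates an algebra $F$ as in (F4), and its centralizer in the symplectic group is $\mathrm{SL}_2(F\otimes\mathbb R)=H$. Thus $\pi(N_O)$ is a congruence quotient of $H$.

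## 3. Slow decay

Put $Z_1=N$ and $Z_2=Z$, with the measures $\nu$ and $\rho$.

**Lemma 3.1.** *Let $k\in\{1,2\}$, and let $P\subset Z_k$ be a relatively compact $K$-invariant set of positive measure. For every $\epsilon>0$ there is $c>0$ such that, for all large $t$,*
$$\|A_t1_P\|_2\ge c\,e^{-k(1/6+\epsilon)t}.$$
*Moreover $A_t\to0$ weakly on $L^2(N)$.*

*Proof.* For $p=(C,\omega,\eta)$, let $\|p\|$ be the operator norm of $\eta$ with respect to the Hodge norm of $C$. This function is $K$-invariant. The map $\eta$ preserves area on $\ker\omega$ and vanishes on its orthogonal complement. Hence $\|p\|\ge1$, equality holds on a circle in each fibre of $N\to M$, and $\|hp\|=\|h\|$ when $h\in G_2$ and $\|p\|=1$.

By (F3) and Oseledets' theorem,
$$\tfrac1t\log\|a_tp\|\to\tfrac16\quad\text{for almost every }p. \tag{3.1}$$
So almost every $a_t$-orbit in $N$ eventually leaves each compact set. Dominated convergence gives the last assertion.

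For a compact $K$-invariant set $\Sigma\subset M$, let $N(\Sigma,R)$ be the set of points $p$ over $\Sigma$ with $\|p\|^2\le e^R$. The ball $\{h\in G_2:\|h\|^2\le e^R\}$ is covered by $O(e^R)$ left translates of the ball with $R=1$. Therefore $N(\Sigma,R)$ is covered by $O(e^R)$ translates of the compact set $N(\Sigma,1)$. Since $\pi$ is an equivariant local diffeomorphism, each fibre of $\pi$ meets $N(\Sigma,R)$ in $O_\Sigma(e^R)$ points.

Let $S_t\subset Z_k$ be the set of points all of whose coordinates lie in $N(\Sigma,(\frac13+2\epsilon)t)$. It is $K$-invariant. Since $m(X)=1$, its measure is $O_\Sigma(e^{k(1/3+2\epsilon)t})$.

Each coordinate projection of $P$ to $M$ pushes its measure forward to a measure bounded by a multiple of $\mu$. As $\mu$ is $a_t$-invariant, (3.1) lets us choose $\Sigma$ so that at least half of $a_tP$ lies in $S_t$ for all large $t$. Then
$$\tfrac12\|1_P\|_2^2\le\langle a_t1_P,1_{S_t}\rangle=\langle A_t1_P,1_{S_t}\rangle\le\|A_t1_P\|_2\,\|1_{S_t}\|_2 ,$$
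which gives the lower bound. ∎

## 4. The geometry of the space of pairs

For $(p,p')\in Z$, we identify the homology lattices of the two surfaces with their common image $\Lambda$. They then have the same $\omega$, $\eta$ and $q$.

### 4.1. One-cylinder pairs

Call $(p,p')$ a *one-cylinder pair* if each of its two surfaces consists of a single horizontal cylinder.

**Lemma 4.1.** *One-cylinder pairs are dense in $Z$. Each is fixed by a nontrivial unipotent element of $B$.*

*Proof.* Suppose a surface consists of one horizontal cylinder, with core class $\gamma$ and height $h$. Then $\gamma$ is primitive, $q(\gamma)=1$, and $\operatorname{Im}\omega$ is $\pm h$ times the Poincaré dual of $\gamma$.

Fix a point of $Z$. A small box in $\mathrm{Hom}(\Lambda,\mathbb C)$ parametrizes deformations of both surfaces at once, if we allow the area to vary. Consider its points with periods in $L^{-1}\mathbb Z^2$. For each of them, let $\pm\gamma$ be the primitive class dual to a multiple of $\operatorname{Im}\omega$.

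Primitive vectors equidistribute among the fifteen nonzero classes modulo $2$. So the points with $q(\gamma)=1$ have asymptotic density $2/3$. By (F5), each of the two surfaces has one cylinder on a subset of density $4/9$. Both subsets lie in the set where $q(\gamma)=1$. Their intersection therefore has lower density at least
$$\tfrac49+\tfrac49-\tfrac23>0 .$$
Rescaling to area one and choosing a nearby $\eta$ proves density.

In a one-cylinder pair, the two cylinders have the same core class $\pm\gamma$, the same height and the same circumference. Hence one horizontal shear acts on both surfaces as the Dehn twist about the core. On homology this twist is $x\mapsto x\pm(x\cdot\gamma)\gamma$. The components of $\eta$ are symplectically orthogonal to $\operatorname{Im}\omega$, so $\eta(\gamma)=0$. The twist thus preserves $\eta$, and the shear fixes both points of $N$. ∎

### 4.2. Simple cylinders

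A cylinder is *simple* if each boundary component is a single saddle connection. In $\mathcal H(2)$, the complement of a simple cylinder is a torus with one slit [Mc3, §7]. We record this description together with the marking of homology.

Fix $(\Lambda,q)\in X$, and let $\omega:\Lambda\to\mathbb R^2$ be the first projection. Write $x\wedge y=\det(\omega(x),\omega(y))$. Call $(\gamma,\delta)\in\Lambda^2$ *admissible* if

- $\gamma\cdot\delta=1$, $q(\gamma)=1$ and $q(\delta)=0$;
- $0<\gamma\wedge\delta<1$;
- no nonzero vector of the lattice $\omega(T)$ lies on the segment $[0,\omega(\gamma)]$, where $T=\langle\gamma,\delta\rangle^\perp\subset\Lambda$.

Given such a pair, slit the torus $\mathbb C/\omega(T)$ along this segment. Glue in the cylinder with circumference vector $\omega(\gamma)$ and crossing vector $\omega(\delta)$. The spin form of the resulting surface is odd, equals $1$ on $\gamma$, and equals $1$ on the nonzero classes of $T/2T$. These properties characterize $q$.

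We thus obtain a point $p(\gamma,\delta)\in N$ over $(\Lambda,q)$. It depends only on $\gamma$ and on $\delta$ modulo $\gamma$. Admissibility is an open condition on the periods, and $p(\gamma,\delta)$ varies continuously with them. Conversely, a point of $N$ having a simple cylinder with core class $\gamma$ and crossing saddle connection $\delta$, oriented so that $\gamma\cdot\delta=1$, equals $p(\gamma,\delta)$.

Let $(\gamma,\delta)$ be admissible, and let $(c,d)$ be a symplectic basis of $T$. Then
$$0<c\wedge\gamma<c\wedge d\quad\Longrightarrow\quad p(\gamma,\delta)=p(c,\,d-\gamma). \tag{4.1}$$
Indeed, the closed geodesics of the torus in class $c$ that miss the slit form a simple cylinder. It is crossed by the saddle connection from the end $\omega(\gamma)$ of the slit to the start $\omega(d)$ of a translate of the slit, and this has class $d-\gamma$. The orthogonal complement of $\langle c,d-\gamma\rangle$ has symplectic basis $(\gamma,\delta-c)$. This change of splitting is a form of McMullen's butterfly move [Mc2].

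**Proposition 4.2.** *The manifold $Z$ is connected.*

*Proof.* **Step 1: reduction to a common simple cylinder.** By Lemma 4.1, every component of $Z$ contains a one-cylinder pair. Under a small perturbation, both surfaces keep a cylinder with the same core class $\gamma$.

Choose the perturbation so that independent homology classes have non-parallel periods. Then both cylinders are simple, since in $\mathcal H(2)$ distinct saddle connections on one boundary component of a cylinder have independent classes. The pair is now $(p(\gamma,\delta),p(\gamma,\delta'))$.

Adjust $\delta'$ by a multiple of $\gamma$ so that $\delta-\delta'\in T$. Since $q(\delta)=q(\delta')=0$, this difference lies in $2T$. It is nonzero because the two points are distinct. So there are an integer $k\ge1$ and a symplectic basis $(c,d)$ of $T$ such that the pair is
$$\big(p(\gamma,\delta),\ p(\gamma,\delta-2kd)\big).$$
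We say such a pair has *type $k$*. Here $2k$ is the divisibility of $\delta-\delta'$ in $\gamma^\perp/\mathbb Z\gamma$. The torus of the second surface has homology $T'=\langle c+2k\gamma,d\rangle$.

**Step 2: all pairs of type $k$ lie in one component.** The form $q$ takes the values $1,0,1,1$ on $\gamma,\delta,c,d$. So it suffices to connect the allowed values of $(\omega,\eta)$ on this basis. Using the connected group $H$, we may normalize $\omega(\gamma)=1$ and disregard $\eta$. Put
$$r=\operatorname{Im}\omega(\delta),\qquad y=(y_1,y_2)=(\operatorname{Im}\omega(c),\operatorname{Im}\omega(d)).$$
The area conditions are $0<r<1$, $0<r-2ky_2<1$ and $c\wedge d=1-r$. The last forces $y\ne0$. For fixed $(r,y)$, it defines an affine plane of possible real parts.

The slit conditions say that $\omega(T)$ and $\omega(T')$ have no nonzero horizontal vector of length at most $1$. The imaginary parts of each lattice form the group $\mathbb Zy_1+\mathbb Zy_2$. If $y_1,y_2$ are rationally independent, there are no nonzero horizontal vectors. Otherwise every such vector has length at least the covolume of its lattice divided by $|y|$. The two covolumes are $1-r$ and $1-r+2ky_2$. Hence all parameters with $c\wedge d=1-r$ and
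$$0<r<1,\qquad 0<|y|<\frac{\min(r,1-r)}{2k+1}$$
are allowed, and they form a connected set.

Any allowed parameter can be joined to this set. First perturb it so that $y_1,y_2$ are rationally independent. Then scale $y$ towards $0$, scaling the real parts of $\omega(c)$ and $\omega(d)$ inversely.

**Step 3: type $k$ is connected to type $1$.** Fix $\epsilon>0$, small in terms of $k$. For $\tau$ near $0$, consider the periods
$$\omega(\gamma)=1,\qquad\omega(\delta)=i(1-\epsilon/2),\qquad\omega(c)=\tfrac12+i\tau,\qquad\omega(d)=i\epsilon ,$$
with a continuous choice of $\eta$.

At $\tau=0$, both $(c,d-\gamma)$ and $(\gamma,\delta-2kd)$ are admissible. For the first, the slit has length $\frac12$ and the shortest horizontal vector of the torus has length $1$. For the second, these lengths are $1$ and $2k+\frac12$. So
$$z_\tau=\big(p(c,d-\gamma),\ p(\gamma,\delta-2kd)\big)$$
is a continuous path in $N\times_XN$ for small $|\tau|$.

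We have $c\wedge\gamma=-\tau$. For small $\tau<0$, the pair $(\gamma,\delta)$ is admissible and (4.1) gives $p(c,d-\gamma)=p(\gamma,\delta)$. So $z_\tau$ has type $k$.

For small $\tau>0$, apply (4.1) to $(c,d-\gamma)$ with the complementary basis $(\gamma,\delta-c)$. This gives $p(c,d-\gamma)=p(\gamma,\delta-2c)$. Since
$$(\delta-2c)-(\delta-2kd)=2(kd-c)$$
and $kd-c$ is primitive in $\gamma^\perp/\mathbb Z\gamma$, the pair $z_\tau$ now has type $1$.

All these paths stay in $Z$ once they meet it, because $Z$ is open and closed in $N\times_XN$. ∎

## 5. Proof of Theorem C

The group $G$ need not act on $Z$, but its Lie algebra $\mathfrak g$ does, by lifting vector fields from $X$. The lifted fields preserve $\rho$.

As an $H$-module, $\mathfrak g=\mathfrak h\oplus(\mathbb R^2\otimes\mathbb R^2)$. Let $\mathfrak u$ be the subalgebra expanded by $\mathrm{Ad}(a_t)$, and put $U=\exp\mathfrak u$. The algebra $\mathfrak u$ is the sum of $e_1\otimes\mathbb R^2$, where the eigenvalue is $e^{t/2}$, and the Lie algebra of the unipotent subgroup of $B$, where it is $e^t$. Integration by parts gives
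$$\langle a_t\Phi,D\chi\rangle=-\langle a_t(\mathrm{Ad}(a_{-t})D)\Phi,\chi\rangle=O(e^{-t/2}) \tag{5.1}$$
for $D\in\mathfrak u$, $\Phi,\chi\in C_c^\infty(Z)$ and $t\ge0$.

### 5.1. Boundary distributions

We use standard facts about $\mathrm{SL}_2(\mathbb R)$; see [Kn]. An irreducible unitary representation with a $K$-fixed unit vector $v_0$ has Laplace eigenvalue $s(1-s)$, where $s\in\frac12+i\mathbb R$ or $s\in(\frac12,1]$. In the model on the circle,
$$a_tv_0=\sum_{j\in\mathbb Z}\varphi_j(t,s)v_j,\qquad \varphi_j(t,s)=\frac1{2\pi}\int_0^{2\pi}\frac{\cos j\theta\,d\theta}{(\cosh t-\sinh t\cos\theta)^{s}} .$$
The vector $v_j=e^{ij\theta}$ has $K$-weight $2j$ and norm at most $1$. Its norm is $1$ in the principal series. For real $s$ it satisfies $\|v_j\|^2=\prod_{0\le l<|j|}\frac{l+1-s}{l+s}$.

For $t\ge1$ we have the uniform estimates
$$|\varphi_j(t,s)|\le\varphi_0(t,\tfrac35)=O(e^{-2t/5})\qquad(\tfrac12\le\operatorname{Re}s\le\tfrac35), \tag{5.2}$$
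$$\varphi_j(t,s)=\mathbf c(s)e^{(s-1)t}+O\big((1+j^2)e^{-t/2}\big)\qquad(\tfrac35\le s\le1), \tag{5.3}$$
where $\mathbf c(s)=\Gamma(s-\frac12)/(\sqrt\pi\,\Gamma(s))>0$. For $j=0$, (5.3) is the usual expansion of the spherical function. For other $j$, the inequality $1-\cos j\theta\le j^2(1-\cos\theta)$ gives $|\varphi_j-\varphi_0|\le j^2(\sinh t)^{-s}$.

Consider the representation of $G_1$ on $L^2(Z)$. Let $\mathcal V\subset L^2(Z)^K$ be the spectral subspace where $s\in(\frac35,1]$. We regard $s$ as a bounded self-adjoint operator on $\mathcal V$.

For $\Phi\in\mathcal V$, define $\Phi_j\in L^2(Z)$ by replacing $v_0$ with $v_j$ in the direct integral decomposition. Then $\Phi_0=\Phi$, the function $\Phi_j$ has weight $2j$, and $\|\Phi_j\|\le\|\Phi\|$. The $K$-Fourier components of a test function decay rapidly, so
$$\beta_\Phi=\sum_{j\in\mathbb Z}\Phi_j$$
is a distribution on $Z$. For each test function $\chi$, the functional $\Phi\mapsto\langle\beta_\Phi,\chi\rangle$ is bounded on $\mathcal V$.

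Estimates (5.3) and (5.2) give
$$\langle a_t\Phi,\chi\rangle=\langle\beta_{\mathbf c(s)e^{(s-1)t}\Phi},\chi\rangle+O_\chi(e^{-t/2}\|\Phi\|)\qquad(\Phi\in\mathcal V), \tag{5.4}$$
$$\langle a_t\Phi,\chi\rangle=O_\chi(e^{-2t/5}\|\Phi\|)\qquad(\Phi\in L^2(Z)^K,\ \Phi\perp\mathcal V). \tag{5.5}$$

**Lemma 5.1.** *For $\Phi\in\mathcal V$ we have $a_\tau\beta_\Phi=\beta_{e^{(s-1)\tau}\Phi}$, and $D\beta_\Phi=0$ for every $D\in\mathfrak u$.*

*Proof.* The operator $\mathbf c(s)^{-1}e^{(1-s)t}$ has norm $O(e^{2t/5})$ on $\mathcal V$. So (5.4) shows that, as distributions,
$$\beta_\Phi=\lim_{t\to\infty}a_t\,\mathbf c(s)^{-1}e^{(1-s)t}\Phi .$$
This proves the first identity.

For the second, we may assume by density that $\Phi$ is the projection to $\mathcal V$ of a $K$-invariant function $\widetilde\Phi\in C_c^\infty(Z)$. Fix a test function $\chi$. The formula
$$\sigma(I)=\langle\beta_{1_I(s)\Phi},D\chi\rangle$$
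defines a finite complex measure on $(\frac35,1]$. Apply (5.1) to $\widetilde\Phi$ and compare with (5.4) and (5.5). It follows that
$$f(t)=\int\mathbf c(s)\,e^{(s-3/5)t}\,d\sigma(s)$$
is bounded for $t\ge0$.

The function $f$ is entire of exponential type. It is bounded on the imaginary axis and tends to $0$ as $t\to-\infty$. By the Phragmén–Lindelöf principle in each quadrant and Liouville's theorem, $f=0$. Hence $\sigma=0$. Its total mass is $\langle\beta_\Phi,D\chi\rangle$. ∎

### 5.2. Supports

Let $P\subset Z$ be a measurable set that is $H$-invariant modulo null sets. Multiplication by $1_P$ commutes with $G_1$. It therefore commutes with the spectral projections and with the maps $\Phi\mapsto\Phi_j$. Put
$$\mathcal V_P=\mathcal V\cap L^2(P),\qquad E_P=\overline{\bigcup_{\Phi\in\mathcal V_P}\operatorname{supp}\beta_\Phi}.$$
The set $E_P$ is $B$-invariant, by Lemma 5.1 and because all the weights are even. Thus $KE_P=G_1E_P$ is closed and $G_1$-invariant.

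**Lemma 5.2.** *Almost every point of $P$ lies in $KE_P$.*

*Proof.* If $\chi$ is a $K$-invariant test function, then $\langle\beta_\Phi,\chi\rangle=\langle\Phi,\chi\rangle$. So every $\Phi\in\mathcal V_P$ vanishes almost everywhere outside $KE_P$. Consequently, functions supported in $P\setminus KE_P$ are orthogonal to $\mathcal V$.

Suppose $P\setminus KE_P$ has positive measure. Choose a relatively compact $K$-invariant subset $P'$ of positive measure. By (5.2), $\|A_t1_{P'}\|=O(e^{-2t/5})$. This contradicts Lemma 3.1 with $k=2$, since $\frac13<\frac25$. ∎

Put $Q=Z\setminus P$.

**Lemma 5.3.** *If $z\in E_P$ and $k_0\in K\setminus\{\pm1\}$, then $k_0z\notin E_Q$.*

*Proof.* Let $x\in X$ be the image of $z$. On a thin tubular neighbourhood $\Omega=K\Omega$ of $K$ in $G$, the map $g\mapsto gx$ lifts to a $K$-equivariant local diffeomorphism $\iota:\Omega\to Z$ with $\iota(1)=z$. It intertwines the actions of $\mathfrak g$. By uniqueness of lifts, $\iota(hg)=h\iota(g)$ for $(g,h)\in G\times H$ near $(1,k_0)$.

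Take $\Phi\in\mathcal V_P$ and $\Phi'\in\mathcal V_Q$. Pull back $\beta=\sum\Phi_j$ and $\beta'=\sum\Phi'_l$ by $\iota$, keeping the same notation. Since $P$ and $Q$ are disjoint and $H$-invariant,
$$\Phi_j(g)\,\Phi'_l(hg)=0\quad\text{for all $j,l$ and almost all $(g,h)$ near }(1,k_0). \tag{5.6}$$

By Lemma 5.1, near $1$ the distribution $\beta$ is the pullback of a distribution $b$ on an open subset of $U\backslash G$. Similarly, near $k_0$ the distribution $\beta'$ is the pullback of some $b'$.

Consider the map
$$\Theta:G\times H\to U\backslash G\times U\backslash G,\qquad \Theta(g,h)=(Ug,Uhg).$$
Since $e_1$ and $k_0e_1$ span $\mathbb R^2$, we have $\mathfrak h+\mathfrak u+\mathrm{Ad}(k_0)\mathfrak u=\mathfrak g$. Hence $\Theta$ is a submersion at $(1,k_0)$. We claim that $b\otimes b'$ vanishes near $\Theta(1,k_0)$.

Convolve on the right by a smooth approximate identity on $G$, shrinking $\Omega$ slightly, and denote the result by a superscript $\epsilon$. This operation commutes with the left actions of $K$ and $\mathfrak u$. So $\beta^\epsilon$ and $\beta'^\epsilon$ are locally the pullbacks of smooth functions $b^\epsilon$ and $b'^\epsilon$, which converge to $b$ and $b'$ as distributions. The functions $\Phi_j^\epsilon$ and $\Phi_l'^\epsilon$ keep their weights. They are bounded in $L^2(\Omega)$ uniformly in $j,l,\epsilon$, and they converge in $L^2(\Omega)$ to $\Phi_j$ and $\Phi'_l$.

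For a test function $\zeta$ on $G\times H$ supported near $(1,k_0)$,
$$\big\langle b^\epsilon\otimes b'^\epsilon,\ \Theta_*(\zeta\,dg\,dh)\big\rangle=\sum_{j,l}\iint\Phi_j^\epsilon(g)\,\Phi_l'^\epsilon(hg)\,\zeta(g,h)\,dg\,dh .$$
Integrate by parts twice along each of the commuting circle actions
$$(g,h)\mapsto(kg,hk^{-1}),\qquad(g,h)\mapsto(g,kh).$$
The first fixes $hg$ and the second fixes $g$. So the $(j,l)$ term is $O_\zeta\big((1+j^2)^{-1}(1+l^2)^{-1}\big)$, uniformly in $\epsilon$. By (5.6), each term tends to zero with $\epsilon$. Therefore
$$\langle b\otimes b',\Theta_*(\zeta\,dg\,dh)\rangle=0 .$$
Since $\Theta$ is a submersion, every test density supported near $\Theta(1,k_0)$ is such a pushforward. This proves the claim, on a product neighbourhood that does not depend on $\Phi$ or $\Phi'$.

If $z\in E_P$ and $k_0z\in E_Q$, we can choose $\Phi$ and $\Phi'$ so that $b$ and $b'$ are nonzero on the two factors of this neighbourhood. Then $b\otimes b'\neq0$ there, a contradiction. ∎

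### 5.3. Conclusion

Put $E=E_P\cup E_Q$. By Lemma 5.2, the closed set $KE$ has full measure, so $KE=Z$.

We show that $E=Z$. Let $z$ be a one-cylinder pair, fixed by a nontrivial unipotent $u\in B$. The set
$$\{Bg\in B\backslash G_1:\ gz\in E\}$$
is a nonempty closed subset of the circle $B\backslash G_1$, invariant under right multiplication by $u$. Every $u$-orbit on this circle converges to the coset $B$. Hence $z\in E$. Such points are dense by Lemma 4.1, so $E=Z$.

Next, $KE_P$ and $KE_Q$ are disjoint. Otherwise there is $z\in E_P$ whose $K$-orbit meets $E_Q$. By Lemma 5.3 it can do so only at $\pm z$, so $z\in E_Q$. Now apply Lemma 5.3 to both $P$ and $Q$. For $k\ne\pm1$ we get $kz\notin E_P\cup E_Q=Z$, which is absurd.

Thus $KE_P$ and $KE_Q$ partition $Z$ into two closed sets. By Proposition 4.2, one of them is empty. By Lemma 5.2, either $P$ or $Q$ is null. This proves Theorem C. ∎

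## 6. Proof of Theorem A

Suppose the theorem is false. The spectrum of each Teichmüller curve is discrete below $1/4$. So there are distinct closed orbits $O_n$, with invariant probability measures $\mu_n$, and real eigenfunctions $f_n\in L^2(\mu_n)$ of norm one and mean zero whose eigenvalues tend to zero. The corresponding spherical functions tend to $1$, so
$$\|gf_n-f_n\|\to0\quad\text{uniformly for $g$ in compact subsets of }G_1. \tag{6.1}$$

### 6.1. Equidistribution

**Lemma 6.1.** *For any unit vectors $f_n\in L^2(\mu_n)$ satisfying (6.1), the measures $|f_n|^2\mu_n$ converge weakly to $\mu$.*

*Proof.* Fix a closed orbit $O$, and take $\alpha$ and $b$ from (F2). For large $n$ we have $O_n\ne O$, so $\alpha$ is finite on $O_n$. Given $c\in(0,1)$, choose $t$ with $A_t\alpha\le c\alpha+b$.

On the set $S=\{\alpha>b/c\}$ we have $A_t\alpha\le2c\alpha$. By the Schur test, $1_SA_t1_S$ has norm at most $2c$ on $L^2(\mu_n)$. By the last property in (F2), for large $R$ the set $S'=\{\alpha>R\}\subset S$ satisfies $1_{S'}A_t=1_{S'}A_t1_S$. Since $\|A_tf_n-f_n\|\to0$, we get
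$$\limsup_n\|1_{S'}f_n\|\le2c .$$

The complement of $S'$ is relatively compact in $M\setminus O$, and $c$ is arbitrary. So every limit of $|f_n|^2\mu_n$ is a probability measure giving no mass to $O$. It is invariant by (6.1). As $O$ was arbitrary, (F1) shows that the limit is $\mu$. ∎

Applying the lemma to $1$, $f_n$ and $(1+f_n)/\sqrt2$ gives
$$\mu_n\to\mu,\qquad f_n^2\mu_n\to\mu,\qquad f_n\mu_n\to0. \tag{6.2}$$

### 6.2. Transfer to congruence quotients

Let $N_n\subset N$ be the preimage of $O_n$, with the measure $\nu_n$ given by $\mu_n$ times Haar measure on the fibres. Lift $f_n$ to $N_n$. Then (6.2) holds with $\nu_n,\nu$ in place of $\mu_n,\mu$, when tested against $C_c(N)$.

Put $Y_n=\pi(N_n)$, a congruence quotient of $H$ by §2.2. Give it the finite invariant measure $m_n$ for which the covering $N_n\to Y_n$ locally preserves measure. Evaluating $\nu_n$ on an open set where $\pi$ is injective shows that $\liminf m_n(Y_n)>0$.

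For real $\chi\in C_c(N)$, define $R_n\chi\in L^2(Y_n,m_n)$ by
$$R_n\chi(y)=\sum_{p\in N_n,\ \pi(p)=y}\chi(p)f_n(p).$$
The map $\pi$ has bounded multiplicity on compact sets. So (6.1) implies
$$\|hR_n\chi-R_n(h\chi)\|\to0\quad\text{uniformly for $h$ in compact subsets of }H. \tag{6.3}$$
Also $\int R_n\chi\,dm_n=\int\chi f_n\,d\nu_n\to0$. Since $m_n(Y_n)$ is bounded below, the projection of $R_n\chi$ onto the constants tends to zero:
$$\|P_1P_2R_n\chi\|\to0. \tag{6.4}$$

Write $\pi_*\chi(x)=\sum_{\pi(p)=x}\chi(p)$, where the sum runs over the whole fibre in $N$.

**Lemma 6.2.** *After passing to a subsequence, there is $\kappa\in[0,1]$ such that for all real $\chi\in C_c(N)$,*
$$\lim_n\|R_n\chi\|^2=\kappa\,\|\pi_*\chi\|_{L^2(X)}^2+(1-\kappa)\,\|\chi\|_{L^2(N)}^2 . \tag{6.5}$$

*Proof.* Define signed Radon measures $\Psi_n$ on $N\times_XN$ by
$$\Psi_n(\zeta)=\int_{Y_n}\ \sum_{p,p'\in N_n\cap\pi^{-1}(y)}\zeta(p,p')\,f_n(p)f_n(p')\ dm_n(y).$$
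Then $\|R_n\chi\|^2=\Psi_n(\chi\otimes\chi)$.

Suppose $\zeta$ is continuous and compactly supported in an open set on which both projections to $N$ are injective. The inequality $|f_n(p)f_n(p')|\le\frac12(f_n(p)^2+f_n(p')^2)$ and (6.2) give
$$\limsup_n|\Psi_n|(|\zeta|)\le\int|\zeta|\,d\rho .$$
So a subsequence of $\Psi_n$ converges to $\psi\rho$, for a measurable function $\psi$ with $|\psi|\le1$.

On the diagonal, which is open and closed, (6.2) gives $\psi=1$. By (6.1) and the Cauchy–Schwarz inequality, $\psi$ is $H$-invariant. By Theorem C, it is almost everywhere equal to a constant $\kappa\le 1$ on $Z$. This proves (6.5).

It remains to show $\kappa\ge0$. Since $\nu(N)=\infty$ and $m(X)=1$, the fibres of $\pi$ have unbounded cardinality. Choose $r$ points in one fibre, and let $\chi$ be the sum of the lifts of one small bump function to neighbourhoods of these points. Then (6.5) gives $\kappa r^2+(1-\kappa)r\ge0$. Let $r\to\infty$. ∎

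### 6.3. The contradiction

Fix a nonzero, nonnegative, $K$-invariant function $\chi\in C_c(N)$.

**Case $\kappa<1$.** By (F4), for $t'\ge t$,
$$\|(A_t-A_{t'})R_n\chi\|\le2C_0e^{-t/4}\|R_n\chi\| .$$
Let $n\to\infty$. By (6.3), and by (6.5) applied to $(A_t-A_{t'})\chi$,
$$\sqrt{1-\kappa}\ \|A_t\chi-A_{t'}\chi\|_{L^2(N)}\le C_\chi e^{-t/4}.$$
Now let $t'\to\infty$. Since $A_{t'}\chi\to0$ weakly, we obtain $\|A_t\chi\|_{L^2(N)}=O(e^{-t/4})$.

But $\chi$ dominates a positive multiple of the indicator function of a $K$-invariant set of positive measure. So this contradicts Lemma 3.1 with $k=1$, since $\frac16<\frac14$.

**Case $\kappa=1$.** By (F4),
$$\|A_tA_t'R_n\chi\|\le\|P_1P_2R_n\chi\|+2C_0e^{-t/4}\|R_n\chi\| .$$
Let $n\to\infty$ and use (6.3), (6.4) and (6.5). This gives
$$\|A_tA_t'\pi_*\chi\|_{L^2(X)}\le2C_0e^{-t/4}\|\pi_*\chi\|_{L^2(X)} .$$
The left side is at least $\int_X\pi_*\chi\,dm=\int_N\chi\,d\nu>0$ for every $t$. This is again a contradiction.

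Theorem A is proved. ∎

## 7. Proof of Corollary B

**(1)** By Theorem A, the norm of $A_1$ on the mean zero subspace $L_0^2(O)$ is bounded away from $1$, uniformly over closed orbits $O$.

Let $\mathcal O$ be the $\mathrm{SL}_2(\mathbb Z)$-orbit of a primitive square-tiled surface. Its Veech group preserves the period lattice, so it lies in $\mathrm{SL}_2(\mathbb Z)$. The corresponding closed orbit is therefore
$$O=\mathrm{SL}_2(\mathbb R)\times_{\mathrm{SL}_2(\mathbb Z)}\mathcal O\cong\mathcal F\times\mathcal O,$$
where $\mathcal F$ is a fundamental domain for $\mathrm{SL}_2(\mathbb Z)$, normalized to have measure one. The action on the second coordinate is through a cocycle $\xi(g,x)\in\mathrm{SL}_2(\mathbb Z)$ that does not depend on $\mathcal O$.

If the graphs were not expanders, there would be mean zero unit vectors $w_n\in\ell^2(\mathcal O_n)$ with $\|\gamma w_n-w_n\|\to0$ for every $\gamma\in\mathrm{SL}_2(\mathbb Z)$. Put $f_n(x,o)=w_n(o)$. For every $g$, dominated convergence gives
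$$\|gf_n-f_n\|^2=\int_{\mathcal F}\|\xi(g,x)w_n-w_n\|^2\,dx\to0 .$$
Hence $\|A_1f_n-f_n\|\to0$, a contradiction. The diameter bound holds for every expander family.

**(2)** By Theorem A for the closed orbits, and by [AGY] for $\mu$, the complementary series occurring in the mean zero subspaces stay a fixed distance from the trivial representation. By [CHH], there are uniform $C,\delta>0$ with
$$|\langle a_tf,f'\rangle|\le Ce^{-\delta t}\|f\|\,\|f'\|$$
for all mean zero $K$-eigenvectors $f,f'$. Sum over the weights and apply the Cauchy–Schwarz inequality.

**(3)** This follows from Theorem A and the Li–Yau inequality $\lambda_1(W)\,\mathrm{area}(W)\le8\pi\,\mathrm{gon}(W)$, in the finite area form used in [Ab]. ∎
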